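\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Pol}{{\mathcal P}}
\newcommand{\db}{\overline{\partial}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title{Spacing and equidistribution of Fekete points in convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
Fekete points of degree $n$ in an arbitrary convex body of $\R^d$ are shown to be equally spaced at scale $1/n$ in the Dubiner and Baran distances, and to approach the equilibrium measure at the rate $1/n$ up to logarithmic factors. The power of $n$ is optimal and all constants depend only on $d$. The rate comes from comparing traces along a Koszul complex.
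\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Main results}
Suppose that $K\subset\R^d$ is a compact set on which no nonzero polynomial vanishes identically, and write $\|\cdot\|_K$ for the supremum norm on $K$. Let $\Pol_n$ be the space of complex polynomials of degree at most $n$, which has dimension $N_n:=\binom{n+d}{d}$. A Fekete set of degree $n$ is a set $X_n\subset K$ of $N_n$ points which maximizes the modulus of the Vandermonde determinant of a basis of $\Pol_n$. By Cramer's rule, its Lagrange polynomials $L_a$ satisfy
\begin{equation}
p=\sum_{a\in X_n}p(a)L_a\quad\text{for all }p\in\Pol_n,\qquad \|L_a\|_K=1. \label{lagrange}
\end{equation}
Let $\nu_n$ be the uniform probability measure on $X_n$, and let
\[ V_K(z):=\sup\left\{ j^{-1}\log|p(z)| \ :\ j\geq1,\ p\in\Pol_j,\ \|p\|_K\leq1\right\},\qquad z\in\C^d, \]
be the extremal function of $K$ (see \cite{klimek}). When $K$ is not pluripolar, Berman, Boucksom, and Witt Nystr\"om \cite{bbwn} proved that
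\begin{equation} \nu_n\rightarrow\mu_K \quad\text{weakly}, \label{limit} \end{equation}
where the equilibrium measure $\mu_K$ is the Monge-Amp\`ere measure of the upper regularization of $V_K$, normalized to have mass one. This leaves open how the points are spaced and how quickly \eqref{limit} takes place. Both questions are addressed here for all convex bodies, i.e., compact convex sets with nonempty interior.

Fekete points crowd toward the boundary, so their spacing is measured by distances adapted to $K$. The Dubiner distance \cite{dubiner} is
\[ \rho(x,y):=\sup_p\frac{|\arccos p(x)-\arccos p(y)|}{\deg p}, \]
where $p$ runs over nonconstant real polynomials with $\|p\|_K\leq1$. The Baran distance $\beta$ is the path distance on the interior of $K$ for the length element
\[ b_K(x,v):=\limsup_{t\rightarrow0^+}t^{-1}V_K(x+itv), \]
extended to $K$ by continuity.

\begin{theorem} \label{spacing}
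Let $K\subset\R^d$ be a convex body. Then $\rho\leq\beta\leq\frac{\pi}{2}\sqrt{d+1}\,\rho$. Every Fekete set $X_n$ of degree $n\geq1$ satisfies
\begin{equation}
\min_{b\in X_n}\rho(x,b)\lesssim\frac1n\qquad\text{and}\qquad \frac{\pi}{2n}\leq\min_{b\in X_n\setminus\{a\}}\rho(a,b)\lesssim\frac1n \label{spacingeq}
\end{equation}
for all $x\in K$ and $a\in X_n$. Moreover, for $0\leq m<n$ and $p\in\Pol_m$,
\begin{equation}
\|p\|_K\lesssim\left(\frac{n}{n-m}\right)^{2d}\max_{a\in X_n}|p(a)|. \label{norming}
\end{equation}
The constants implicit in ``$\lesssim$'' depend only on $d$.
\end{theorem}

The lower bound in \eqref{spacingeq} is Dubiner's. The question of equal spacing in these distances comes from the work of Bos, Levenberg, and Waldron \cite{blw1,blw2}, who settled it for the sphere, the ball, and the simplex. Inequality \eqref{norming} shows that Fekete sets of degree $\lceil(1+\epsilon)m\rceil$ are optimal meshes for $\Pol_m$; the general argument of \cite{bbcl} needs degree about $m\log m$. The geometric ingredients of the proof, a doubling property and rapidly decreasing polynomials, are in substance those which Dai and Prymak \cite{dp} used to construct optimal meshes. Short proofs of both are included.

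The principal result concerns the speed of convergence. Let $W_1(\nu,\mu)$ be the supremum of $\int\phi\,d(\nu-\mu)$ over real functions $\phi$ which are $1$-Lipschitz for the norm with unit ball $K-K$.

\begin{theorem} \label{rate}
Let $K\subset\R^d$ be a convex body and let $X_n$ be a Fekete set of degree $n\geq1$. For every $k\geq1$ and $f\in\Pol_k$,
\begin{equation}
\left|\int f\,d\nu_n-\int f\,d\mu_K\right|\lesssim\frac{k\log^2(2n)}{n}\,\|f\|_K. \label{moments}
\end{equation}
Furthermore,
\begin{equation}
\frac1n\lesssim W_1(\nu_n,\mu_K)\lesssim\frac{\log^3(2n)}{n}. \label{wasserstein}
\end{equation}
The implicit constants depend only on $d$.
\end{theorem}

For $d=1$, estimates of this strength follow from logarithmic potential theory; see Blatt \cite{blatt} and the monograph \cite{ab}. In higher dimensions, Lev and Ortega-Cerd\`a \cite{lo} found the optimal rate when $K$ is replaced by an entire compact complex manifold carrying a smooth positively curved line bundle. Their proof depends on rapid decay of the Bergman kernel, which fails for real sets. The best previous results known to the author for real bodies rest on the method of Dinh, Ma, and Nguy\^en \cite{dmn}, adapted to real sets by Vu \cite{vu}. For Lipschitz test functions that method gives a rate $n^{-c}$ with $c\leq1/36$. By \eqref{wasserstein}, the correct exponent is $1$. Whether the logarithms can be removed is not decided here.

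The upper bounds use convexity only through the H\"older condition
\begin{equation}
V_K(z)\leq C_0\dist(z,K)^\alpha\qquad\text{whenever }\dist(z,K)\leq1, \label{holder}
\end{equation}
where $C_0,\alpha>0$, and they apply to other interpolation nodes as well. Call $X\subset K$ unisolvent for $\Pol_n$ when restriction to $X$ is a bijection from $\Pol_n$ onto $\C^X$. Its Lebesgue constant is the least $\Lambda$ such that $\|p\|_K\leq\Lambda\max_X|p|$ on $\Pol_n$. By \eqref{lagrange}, a Fekete set has $\Lambda\leq N_n$.

\begin{theorem} \label{general}
Suppose that $K\subset[-1,1]^d$ is compact and satisfies \eqref{holder}. Let $n,k\geq1$, and let $X\subset K$ be unisolvent for $\Pol_n$ with Lebesgue constant $\Lambda$. Then every $f\in\Pol_k$ satisfies
\[ \left|\frac{1}{N_n}\sum_{a\in X}f(a)-\int f\,d\mu_K\right|\lesssim k\,\frac{\log^2(2n)+\log\Lambda}{n}\,\|f\|_K, \]
with implicit constant depending only on $(d,C_0,\alpha)$.
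\end{theorem}

The proof regards $T(n):=\sum_{a\in X_n}f(a)$ as the trace of an operator on $\Pol_n$ which agrees with multiplication by $f$ on a subspace of codimension $O(kn^{d-1})$. Up to errors of that rank, these operators commute with the differential in the Koszul complex of $d+1$ polynomials. If the complex is exact with polynomial bounds, a determinant estimate shows that the alternating sum of the traces is $O(kn^{d-1}\log n)$. Thus $T$ has small differences of order $d+1$, even with step comparable to $n$, and this forces $n^{-d}T(n)$ to converge quickly. The theorem \eqref{limit} is needed only to identify the limit. The operators must be self-adjoint, so the argument does not cover general compact subsets of $\C^d$.

\subsection{Examples}
{\bf Example 1 (Interval).} For $K=[-1,1]$, the set $X_n$ consists of $\pm1$ and the critical points of the Legendre polynomial of degree $n$. Consequently
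\[ \int x^2d\nu_n=\frac{1}{n+1}\left(2+\frac{(n-1)(n-2)}{2n-1}\right)=\frac12+\frac{1}{4n}+O(n^{-2}), \]
while $\int x^2d\mu_K=1/2$. The power of $n$ in \eqref{moments} therefore cannot be improved even for a fixed polynomial.

{\bf Example 2 (Ball).} On the unit ball of $\R^d$, $\mu_K$ is a multiple of $(1-|x|^2)^{-1/2}dx$. Theorem \ref{spacing} recovers the spacing theorem of \cite{blw1} in this case. Theorem \ref{rate} says that equal-weight quadrature at the Fekete points integrates Lipschitz functions against this density with error $N_n^{-1/d}$ up to logarithms, and no rule with $N_n$ nodes achieves a better power.

{\bf Example 3 (Sets with cusps).} By a theorem of Paw{\l}ucki and Ple\'sniak \cite{pp}, \eqref{holder} holds for all uniformly polynomially cuspidal sets. These include the closures of bounded Lipschitz domains and of bounded open subanalytic sets. The exponent $\alpha$ may be very small, but it affects only the constant in Theorem \ref{general}.

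\subsection{Structure of the paper}
Section \ref{spacingsec} proves Theorem \ref{spacing} by elementary convex geometry. Section \ref{ratesec} establishes the trace inequality, reduces Theorem \ref{general} to Lemma \ref{koszul}, and deduces Theorem \ref{rate}. Lemma \ref{koszul}, which supplies the Koszul complex, is proved in Section \ref{koszulsec}. Section \ref{further} applies the results to Christoffel functions and optimal designs.

\section{Proof of Theorem \ref{spacing}} \label{spacingsec}
\subsection{Comparison of distances}
Let $\mathcal L$ be the compact set of real affine functions $\ell$ with $0\leq\ell\leq1$ on $K$, and write $\ell'$ for the linear part of $\ell$. All estimates will be made in the distance
\[ \sigma(x,y):=\max_{\ell\in\mathcal L}\left|\sqrt{\ell(x)}-\sqrt{\ell(y)}\right|, \]
which is an affine-invariant version of the one used in \cite{dp}. It is continuous and is at most $1$.

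\begin{proposition} \label{distances}
On any convex body, $2\sigma\leq\rho\leq\beta\leq\pi\sqrt{d+1}\,\sigma$.
\end{proposition}
\begin{proof}
If $1-2\ell=\cos\theta$ with $0\leq\theta\leq\pi$, then $\sqrt\ell=\sin(\theta/2)$, which gives the first inequality. The second follows by integrating Baran's inequality \cite{baran}: for real $p$ with $\|p\|_K\leq1$ and interior points $x$,
\[ |\partial_vp(x)|\leq(\deg p)\,b_K(x,v)\sqrt{1-p(x)^2}. \]

The third uses an inscribed ellipse, as in \cite{sarantopoulos}. Let $c$ be the centroid of $K$. The inclusion $K-c\subset-d(K-c)$ implies that $\ell(c)\geq1/(d+1)$ whenever $\ell\in\mathcal L$ has maximum $1$ on $K$. Fix an interior point $x$ and $v\neq0$, and define $\tau$ and $\Phi$ by
\[ \frac1\tau=\sqrt{d+1}\sup_{\ell\in\mathcal L\setminus\{0\}}\frac{|\ell'(v)|}{\sqrt{\ell(x)}},\qquad \Phi(\zeta)=c+\frac{1+\cos\zeta}{2}(x-c)+(\tau\sin\zeta)v. \]
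The function $\ell\circ\Phi$ is nonnegative on $\R$ exactly when $\tau^2\ell'(v)^2\leq\ell(x)\ell(c)$. This holds for every $\ell\in\mathcal L$ with maximum $1$, so $\Phi(\R)\subset K$. For $s>0$, the map $\Psi:=c+2(\Phi-c)/(1+\cosh s)$ also sends $\R$ into $K$, and
\[ \Psi(is)=x+2i\tau\tanh(s/2)v. \]
If $p\in\Pol_j$, then $p\circ\Psi$ is a trigonometric polynomial of degree at most $j$, so $|p(\Psi(is))|\leq e^{js}\|p\|_K$. Hence $V_K(\Psi(is))\leq s$ and $b_K(x,v)\leq1/\tau$.

Now let $x,y$ be interior points and $0<t<1$. By Cauchy-Schwarz,
\[ \ell(x+t(y-x))\geq t(1-t)\left(\sqrt{\ell(x)}+\sqrt{\ell(y)}\right)^2, \]
and therefore $b_K(x+t(y-x),y-x)\leq\sqrt{d+1}\,\sigma(x,y)/\sqrt{t(1-t)}$. Integration in $t$ proves the third inequality in the interior. In particular, $\beta$ extends continuously to $K\times K$, and the inequalities persist there.
\end{proof}

\subsection{Packing and peak polynomials}
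For $x\in K$ and $r>0$, define a norm on $\R^d$ by
\[ \|v\|_{x,r}:=\max_{\ell\in\mathcal L}|\lambda_\ell(v)|,\qquad \lambda_\ell:=\frac{\ell'}{r(\sqrt{\ell(x)}+r)}. \]
Suppose $s,t\geq0$. If $|s-t|\leq r$, then $|s^2-t^2|\leq2r(t+r)$. If instead $|s-t|\geq Mr$ with $M\geq1$, then $s+t\geq\max(t,r)$, so $|s^2-t^2|\geq Mr(t+r)/2$. For $y\in K$ it follows that
\begin{align}
\left|\sqrt{\ell(y)}-\sqrt{\ell(x)}\right|\leq r&\ \Longrightarrow\ |\lambda_\ell(y-x)|\leq2, \label{near}\\
\sigma(x,y)\geq Mr&\ \Longrightarrow\ \|y-x\|_{x,r}\geq M/2. \label{far}
\end{align}

\begin{lemma} \label{packing}
If $R\geq1$, a $\sigma$-ball of radius $Rr$ contains at most $(17R^2)^d$ points whose mutual $\sigma$-distances are at least $r$.
\end{lemma}
\begin{proof}
Let $x$ be the center. For $y$ in the ball, $\sqrt{\ell(x)}+Rr\leq2R(\sqrt{\ell(y)}+r)$, so $\|\cdot\|_{y,r}\leq2R^2\|\cdot\|_{x,Rr}$. In the norm $\|\cdot\|_{x,Rr}$, the points are therefore $1/(4R^2)$-separated by \eqref{far}, and they lie within distance $2$ of $x$ by \eqref{near}. Comparing volumes bounds their number by $(1+16R^2)^d$.
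\end{proof}

\begin{lemma} \label{peak}
For each $x\in K$ and integer $m\geq1$, there is $q_m\in\Pol_{2dm}$ such that $q_m(x)=1$, $0\leq q_m\leq1$ on $K$, and $q_m(y)\leq7/8$ whenever $\sigma(x,y)\geq10d/m$.
\end{lemma}
\begin{proof}
Set $r:=2/m$. The family $\mathcal L$ is first reduced to $d$ of its members by Auerbach's maximal determinant argument (compare \cite[Lemma 1]{gressman}). Choose $\ell_1,\ldots,\ell_d\in\mathcal L$ maximizing $|\det(\lambda_{\ell_1},\ldots,\lambda_{\ell_d})|$. By Cramer's rule, each $\lambda_\ell$ is a combination of the $\lambda_{\ell_i}$ with coefficients in $[-1,1]$. If $\sigma(x,y)\geq5dr$, then \eqref{far} gives $|\lambda_{\ell_i}(y-x)|>2$ for some $i$, and \eqref{near} gives
\begin{equation} \left|\sqrt{\ell_i(y)}-\sqrt{\ell_i(x)}\right|>2/m. \label{oneform} \end{equation}

For each $i$, write $\ell_i(y)=\sin^2(\theta/2)$ and $\ell_i(x)=\sin^2(\theta_0/2)$, and put
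\[ \phi_i(y):=1-\frac{1}{4m}\sum_{|j|<m}\left(1-\frac{|j|}{m}\right)(\cos j\theta-\cos j\theta_0)^2. \]
This is a polynomial in $y$ of degree less than $2m$ with $\phi_i(x)=1$ and $0\leq\phi_i\leq1$ on $K$. In terms of the Fej\'er kernel $F(u):=\sin^2(mu/2)/(m\sin^2(u/2))$, the sum over $j$ equals
\[ m+\tfrac12F(2\theta)+\tfrac12F(2\theta_0)-F(\theta-\theta_0)-F(\theta+\theta_0). \]
Under \eqref{oneform}, subadditivity of $|\sin|$ gives $|\sin((\theta\pm\theta_0)/2)|\geq2/m$. The sum is then at least $m/2$, so $\phi_i(y)\leq7/8$. Take $q_m:=\phi_1\cdots\phi_d$.
\end{proof}

\subsection{Application to Fekete sets}
The remaining step inserts a localized polynomial into \eqref{lagrange}, a device used on the sphere by Marzo and Ortega-Cerd\`a \cite{mo}.

\begin{proof}[Proof of Theorem \ref{spacing}]
The comparison of $\rho$ and $\beta$ is contained in Proposition \ref{distances}. Testing $\rho$ on $L_a$ shows that $\rho(a,b)\geq\pi/(2n)$ for distinct $a,b\in X_n$, and hence $\sigma(a,b)\geq1/(2n\sqrt{d+1})$.

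Let $A$ be a positive integer to be chosen depending only on $d$. Fix $x\in K$ and an integer $u$ with $8dA\leq u\leq n$. Choose $J\geq0$ with $8dA2^J\leq u<16dA2^J$, and set
\[ q:=\prod_{j=0}^J\left(q_{2^{J-j}}\right)^{A(j+1)},\qquad r_j:=10d\,2^{j-J}. \]
Then $\deg q\leq2dA2^J\sum_{j\geq0}(j+1)2^{-j}\leq u$. Also $q(x)=1$, $0\leq q\leq1$ on $K$, and $q(y)\leq(7/8)^{A(j+1)}$ when $\sigma(x,y)\geq r_j$; there are no such $y$ for $j\geq J$. By Lemma \ref{packing}, at most $C_d(A2^jn/u)^{2d}$ points of $X_n$ lie within $\sigma$-distance $r_{j+1}$ of $x$. Thus, for $A$ sufficiently large,
\begin{equation}
\sum_{\substack{a\in X_n\\ \sigma(x,a)\geq r_0}}q(a)\leq C_d\left(\frac nu\right)^{2d}\sum_{j\geq0}(A2^j)^{2d}\left(\frac78\right)^{A(j+1)}\leq\frac12\left(\frac nu\right)^{2d}. \label{tail}
\end{equation}

Take $u=n$. By \eqref{lagrange}, $1=q(x)\leq\sum_aq(a)$, so \eqref{tail} forces some $a\in X_n$ to satisfy $\sigma(x,a)<r_0\lesssim1/n$. If $n<8dA$, the bound $\sigma(x,a)\lesssim1/n$ is automatic. This proves the first part of \eqref{spacingeq}. The closed $\rho$-balls of radius $C/n$ about the points of $X_n$ therefore cover the connected set $K$, so each of them meets another. This proves the rest of \eqref{spacingeq}.

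For \eqref{norming}, take $u=n-m$. Adding the points with $\sigma(x,a)<r_0$ to \eqref{tail} gives $\sum_aq(a)\lesssim(n/u)^{2d}$, and applying \eqref{lagrange} to $pq$ bounds $|p(x)|$ as required. If $n-m<8dA$, the Lebesgue constant bound $N_n\leq(2n)^d$ suffices.
\end{proof}

\section{Proofs of Theorems \ref{rate} and \ref{general}} \label{ratesec}
\subsection{Traces and perturbations of low rank}
The following estimate uses the classical perturbation determinant. What matters is that the condition number enters only through its logarithm.

\begin{lemma} \label{trace}
Let $A$ and $A'$ be operators of norm at most one on finite-dimensional complex Hilbert spaces $H$ and $H'$. Suppose that $G:H\rightarrow H'$ is invertible and $GA-A'G$ has rank at most $r$. Then
\[ |\tr A-\tr A'|\leq4r\log\left(2+\|G\|\,\|G^{-1}\|\right). \]
\end{lemma}
\begin{proof}
Let $\kappa:=\|G\|\,\|G^{-1}\|$. The operator $R:=A-G^{-1}A'G$ has rank at most $r$ and norm at most $1+\kappa$. On the circle $|z|=2$ one has $\|(z-A)^{-1}\|\leq1$, so
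\[ h(z):=\log\left|\frac{\det(z-A')}{\det(z-A)}\right|=\log\left|\det\left(I+(z-A)^{-1}R\right)\right|\leq M:=r\log(2+\kappa). \]
On the other hand,
\[ h(z)=\mathrm{Re}\sum_{j\geq1}\frac{\tr A^j-\tr(A')^j}{jz^j}. \]
Thus $M-h$ is nonnegative on the circle, has mean $M$, and has a first Fourier coefficient of modulus $|\tr A-\tr A'|/4$. That modulus cannot exceed the mean.
\end{proof}

Fix a real $f\in\Pol_k$ with $k\geq1$ and $\|f\|_K\leq1$. For a set $X$ which is unisolvent for $\Pol_j$ with Lebesgue constant at most $\Lambda$, give $\Pol_j$ the Hilbert norm $\|p\|_{\ell^2(X)}$. Then
\begin{equation} \Lambda^{-1}\|p\|_K\leq\|p\|_{\ell^2(X)}\leq N_j^{1/2}\|p\|_K. \label{discrete} \end{equation}
Let $A_Xp\in\Pol_j$ be the interpolant of $fp$ on $X$. The operator $A_X$ is self-adjoint with eigenvalues $f(a)$, $a\in X$. It has norm at most one, and
\begin{equation} \tr A_X=\sum_{a\in X}f(a),\qquad A_Xp=fp\quad\text{for }p\in\Pol_{j-k}. \label{mult} \end{equation}
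Here $\Pol_j:=\{0\}$ and $N_j:=0$ for $j<0$. Codimensions will be estimated by $N_j-N_{j-k}\leq k(j+1)^{d-1}$.

\begin{proposition} \label{compare}
Let $0\leq j\leq j'$. If $X$ and $X'$ are unisolvent for $\Pol_j$ and $\Pol_{j'}$, respectively, with Lebesgue constants at most $\Lambda$, then
\[ \left|\sum_{a\in X}f(a)-\sum_{a\in X'}f(a)\right|\leq4(k+j'-j)(j'+1)^{d-1}\log(2+\Lambda^2N_{j'}). \]
\end{proposition}
\begin{proof}
Let $H'$ be $\Pol_{j'}$ with the norm of $\ell^2(X')$, and let $W$ be the orthogonal complement of $\Pol_j$ in $H'$. Let $H:=\Pol_j\oplus W$, where the first summand has the norm of $\ell^2(X)$. By \eqref{discrete}, the map $G(p,w):=p+w$ satisfies $\|G\|\,\|G^{-1}\|\leq\Lambda^2N_{j'}$. By \eqref{mult}, $G(A_X\oplus0)-A_{X'}G$ vanishes on $\Pol_{j-k}$. Apply Lemma \ref{trace}.
\end{proof}

\subsection{Koszul complexes and Theorem \ref{general}}
Proposition \ref{compare} is useful only for nearby degrees. Distant degrees will be related by an exact sequence. In this subsection and in Section \ref{koszulsec}, $K$ is as in Theorem \ref{general}, and $C$ denotes a constant depending only on $(d,C_0,\alpha)$ whose value may change between occurrences.

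Let $s\geq1$ and $m\geq(d+1)s$ be integers, and let $e_0,\ldots,e_d$ be the standard basis of $\C^{d+1}$. Given $p_0,\ldots,p_d\in\Pol_s$, set
\[ E:=\bigoplus_{i=0}^{d+1}E_i,\qquad E_i:=\left(\textstyle\bigwedge^i\C^{d+1}\right)\otimes\Pol_{m-is}. \]
The Koszul differential $\delta$ is zero on $E_0$ and is otherwise given by
\[ \delta(e_{j_1}\wedge\cdots\wedge e_{j_i}\otimes P):=\sum_{l=1}^i(-1)^{l-1}e_{j_1}\wedge\cdots\widehat{e_{j_l}}\cdots\wedge e_{j_i}\otimes p_{j_l}P. \]
It satisfies $\delta^2=0$. For $g\in E$, let $\|g\|_K$ be the largest supremum norm of a coefficient of $g$.

\begin{lemma} \label{koszul}
For all such $s$ and $m$, there are $p_0,\ldots,p_d\in\Pol_s$ with $\|p_j\|_K\leq m^C$ for which every $g\in E$ with $\delta g=0$ can be written as $g=\delta h$ with $h\in E$ and $\|h\|_K\leq m^C\|g\|_K$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{general} assuming Lemma \ref{koszul}]
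It suffices to treat real $f$ with $\|f\|_K\leq1$. Fix a Fekete set $X_j$ of each degree $j\geq0$ and let $T(j):=\sum_{a\in X_j}f(a)$. By Proposition \ref{compare} with $j=j'=n$, one may assume that $X=X_n$.

The first step is the difference estimate
\begin{equation}
\left|\sum_{i=0}^{d+1}(-1)^i\binom{d+1}{i}T(m-is)\right|\lesssim km^{d-1}\log m\qquad(s\geq1,\ m\geq(d+1)s). \label{difference}
\end{equation}
Make $E$ a Hilbert space by giving each coefficient in $E_i$ the norm of $\ell^2(X_{m-is})$. By \eqref{discrete}, this norm is within a factor $m^C$ of $\|\cdot\|_K$. Lemma \ref{koszul} says that $\delta$ maps $(\ker\delta)^\perp$ bijectively onto $\ker\delta$, and that this bijection and its inverse have norm at most $m^C$. The operator $\delta^*$ vanishes on $(\ker\delta)^\perp$ and restricts on $\ker\delta$ to the adjoint of this bijection. Hence $\delta+\delta^*$ and its inverse have norm at most $m^C$. Since $\delta+\delta^*$ reverses the parity of $i$, it restricts to an isomorphism
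\[ G:\bigoplus_{i\text{ even}}E_i\longrightarrow\bigoplus_{i\text{ odd}}E_i,\qquad\|G\|\,\|G^{-1}\|\leq m^C. \]

Let $A$ act on each coefficient in $E_i$ by $A_{X_{m-is}}$. By \eqref{mult}, $A$ is multiplication by $f$ on the subspace
\[ E':=\bigoplus_i\left(\textstyle\bigwedge^i\C^{d+1}\right)\otimes\Pol_{m-is-k}. \]
Since $\delta E'\subset E'$, the commutator $\delta A-A\delta$ vanishes on $E'$, and so has rank $O(km^{d-1})$. Because $A$ is self-adjoint, $\delta^*A-A\delta^*$ has the same rank. Lemma \ref{trace}, applied to $G$ and the restrictions of $A$ to the even and odd parts of $E$, now gives \eqref{difference}.

The second step converts \eqref{difference} into a statement about dilations. Extend $T$ to real $s\geq1$ by $T(s):=T(\lfloor s\rfloor)$. Let $D$ be the operator $Dg(s):=g(2s)$, and define
\[ g_i:=(D-2^i)(D-2^{i+1})\cdots(D-2^d)T,\qquad0\leq i\leq d. \]
Write $\prod_{i=0}^d(t-2^i)=\sum_{l=0}^{d+1}c_lt^l$, so that $g_0(s)=\sum_lc_lT(2^ls)$. The functional $u\mapsto\sum_lc_lu(2^l)$ on sequences $u(0),\ldots,u(2^{d+1})$ annihilates polynomials of degree at most $d$. These polynomials form the common kernel of the functionals
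\[ u\mapsto\sum_{i=0}^{d+1}(-1)^i\binom{d+1}{i}u(j-i),\qquad d+1\leq j\leq2^{d+1}, \]
so the first functional is a linear combination of these, with coefficients depending only on $d$. Taking $u(j)=T(js)$ and using \eqref{difference} gives
\begin{equation} |g_0(s)|\lesssim ks^{d-1}\log(2s) \label{gzero} \end{equation}
for integers $s\geq1$. Replacing a real $s$ by $\lfloor s\rfloor$ changes each degree occurring in $g_0(s)$ by at most $2^{d+1}$. Proposition \ref{compare} therefore extends \eqref{gzero} to all real $s\geq1$.

The factors $D-2^i$ with $i<d$ can now be removed one at a time. One has $g_{i+1}(2s)=g_i(s)+2^ig_{i+1}(s)$, so for $2^J\leq s<2^{J+1}$,
\[ g_{i+1}(s)=\sum_{l=1}^J2^{i(l-1)}g_i(2^{-l}s)+2^{iJ}g_{i+1}(2^{-J}s). \]
The last term is $O(s^i)$, since $|T(j)|\leq N_j$ bounds $g_{i+1}$ on $[1,2]$. If $g_i$ obeys the bound in \eqref{gzero}, the sum is at most a constant times
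\[ ks^{d-1}\log(2s)\sum_{l=1}^J2^{l(i-d+1)}. \]
For $i\leq d-2$ this reproduces the same bound for $g_{i+1}$. For $i=d-1$ it costs one more logarithm. The outcome is
\[ |T(2s)-2^dT(s)|=|g_d(s)|\lesssim ks^{d-1}\log^2(2s). \]
Divide by $(2s)^d$ and sum over $s=n,2n,\ldots,2^{l-1}n$ to obtain
\[ \left|\frac{T(2^ln)}{(2^ln)^d}-\frac{T(n)}{n^d}\right|\lesssim\frac{k\log^2(2n)}{n} \]
uniformly in $l$. Condition \eqref{holder} implies that $K$ is not pluripolar, so by \eqref{limit} the first quotient tends to $\frac{1}{d!}\int f\,d\mu_K$ as $l\rightarrow\infty$. Since $d!\,N_n/n^d=1+O(1/n)$ and $|T(n)|\leq N_n$, the theorem follows.
\end{proof}

\subsection{The case of convex bodies}
\begin{proof}[Proof of Theorem \ref{rate}]
The statement is invariant under invertible affine maps. By John's theorem, assume that $B(0,1/d)\subset K\subset B(0,1)$. The norm defining $W_1$ is then comparable to the Euclidean norm.

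Given $x\in K$, choose an orthonormal basis $v_1,\ldots,v_d$ with $x=-|x|v_1$, and let $y_j:=v_j/d\in K$. The parallelepiped
\[ \Pi:=\Big\{x+\frac1d\sum_{j=1}^dt_j(y_j-x)\ :\ 0\leq t_j\leq1\Big\} \]
lies in $K$, and $|\det(y_1-x,\ldots,y_d-x)|=d^{-d}(1+d|x|)$. It is thus the image of $[-1,1]^d$ under an affine map which is bi-Lipschitz with constants depending only on $d$. The extremal function of that cube is $\max_j\log|z_j+\sqrt{z_j^2-1}|$, with branches chosen to make the logarithms nonnegative \cite{klimek}. Hence $V_K(z)\leq V_\Pi(z)\lesssim|z-x|^{1/2}$ for $|z-x|\leq1$. So \eqref{holder} holds with $\alpha=1/2$ and $C_0$ depending only on $d$, and Theorem \ref{general} gives \eqref{moments}.

Next let $\phi$ be $1$-Lipschitz with $\phi(0)=0$, and extend it to a Lipschitz function on $[-1,1]^d$. Jackson's theorem on the cube provides $f_j\in\Pol_{2^j}$ with $\|\phi-f_j\|_K\lesssim2^{-j}$. Choose $J$ with $2^J\leq n<2^{J+1}$. By \eqref{moments}, each of $f_0,f_1-f_0,\ldots,f_J-f_{J-1}$ has integral $O(n^{-1}\log^2(2n))$ against $\nu_n-\mu_K$. The remainder $\phi-f_J$ contributes $O(1/n)$. This proves the upper bound in \eqref{wasserstein}.

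For the lower bound, testing $\sigma$ on the functions $(1+x_j)/2$ shows that $|x-y|\lesssim\sigma(x,y)$. By Theorem \ref{spacing}, any closed cube $Q\subset K$ contains at least $c_dm^d|Q|$ points of $X_m$ once $m$ is large. By \eqref{limit}, $\mu_K$ therefore dominates a fixed multiple of Lebesgue measure on $K$. For a small $c$ depending only on $d$, the Euclidean balls of radius $c/n$ about the $N_n$ points of $X_n$ cover at most half the volume of $K$. The function $\dist(\cdot,X_n)$ thus has integral $\gtrsim1/n$ against $\mu_K$, and it has integral zero against $\nu_n$.
\end{proof}

\section{Proof of Lemma \ref{koszul}} \label{koszulsec}
\subsection{Weighted norms on projective space}
Identify $P\in\Pol_j$ with the form $Z_0^jP(Z_1/Z_0,\ldots,Z_d/Z_0)$ on $\C^{d+1}$, and hence with a section of $\mathcal O(j)$ over $\PP^d$. Let $U$ be the upper semicontinuous regularization on $\C^{d+1}$ of
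\[ \sup\left\{j^{-1}\log|P(Z)|\ :\ j\geq1,\ P\in\Pol_j,\ \|P\|_K\leq1\right\}. \]
By \eqref{holder}, the polynomials in this supremum are bounded by $e^{C_0j}$ on a unit ball of $\C^d$ centered in $K$, and so satisfy $|P(Z)|\leq(C|Z|)^j$. The coordinate functions give $U\geq\log\max_l|Z_l|$. Thus $U$ is plurisubharmonic, and
\begin{equation}
U(tZ)=U(Z)+\log|t|,\qquad\big|U(Z)-\log|Z|\big|\leq C,\qquad|P|\leq\|P\|_Ke^{jU} \label{ubasic}
\end{equation}
for $Z\neq0$ and $P\in\Pol_j$. Also $U(1,z)\leq C_0\dist(z,K)^\alpha$ when $\dist(z,K)<1$.

For each integer $j$, give $\mathcal O(j)$ the pointwise norm $|P|e^{-jU}$. For $j\geq0$, let $\|\cdot\|_{(j)}$ be the resulting $L^2$ norm on sections and on $\mathcal O(j)$-valued forms, taken with respect to the Fubini-Study metric of total volume one.

For $j\geq1$, one has $jU(1,z)\leq C_0$ on every complex ball of radius $(2j)^{-1/\alpha}$ centered in $K$. The sub-mean value inequality on these balls, together with \eqref{ubasic}, gives
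\begin{equation} \|P\|_{(j)}\leq\|P\|_K\leq(j+2)^C\|P\|_{(j)},\qquad P\in\Pol_j, \label{ltwo} \end{equation}
and this is trivially true for $j=0$. Cauchy's estimate on the same balls bounds $\|\partial P/\partial Z_l\|_K$ by $(j+2)^C\|P\|_K$ for $l\geq1$. Euler's identity gives the same bound for $l=0$. Applying \eqref{ubasic} to these derivatives yields
\begin{equation} |\nabla P(Z)|\leq(j+2)^C\|P\|_Ke^{jU(Z)}\qquad\text{for }|Z|=1. \label{gradient} \end{equation}

Two standard $L^2$ theorems will be used.
\begin{enumerate}
\item[(A)] (Ohsawa and Takegoshi \cite{ot}, applied $d$ times.) Let $\psi$ be plurisubharmonic on the unit ball $\mathbb B\subset\C^{d+1}$, and let $Y$ be a complex line through the origin. Every holomorphic $F_0$ on $Y\cap\mathbb B$ with $\int_{Y\cap\mathbb B}|F_0|^2e^{-\psi}<\infty$ has a holomorphic extension $F$ to $\mathbb B$ with $\int_{\mathbb B}|F|^2e^{-\psi}\leq C_d\int_{Y\cap\mathbb B}|F_0|^2e^{-\psi}$.
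\item[(B)] (H\"ormander's estimate, in Demailly's form \cite{demailly82}.) If $j\geq0$, $q\geq1$, and $w$ is a $\db$-closed $L^2$ form of type $(0,q)$ on $\PP^d$ with values in $\mathcal O(j)$, then $w=\db u$ with $\|u\|_{(j)}\leq C_d\|w\|_{(j)}$.
\end{enumerate}
To see that the general theorem gives (B), regard $w$ as a $(d,q)$-form with values in $\mathcal O(j+d+1)$. The metric $e^{-2jU}|Z|^{-2(d+1)}$ on that bundle has curvature bounded below by a positive multiple of the Fubini-Study form, independently of $j$.

\subsection{Choice of the polynomials}
The polynomials $p_j$ must have no common zero on $\PP^d$, with a quantitative margin.

\begin{proposition} \label{generators}
For every $s\geq1$ there is $p=(p_0,\ldots,p_d)\in\Pol_s^{d+1}$ such that $\|p_j\|_K\leq(2s)^C$ for all $j$ and $|p(Z)|\geq(2s)^{-C}e^{sU(Z)}$ for all $Z\neq0$.
\end{proposition}
\begin{proof}
The first step follows Demailly's approximation argument \cite{demailly92}. Fix a unit vector $Z^0$ and apply (A) with $\psi=2sU$ to the function $tZ^0\mapsto t^se^{sU(Z^0)}$, whose weighted integral over the unit disc is $\pi$. Let
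\[ P(Z):=\frac{1}{2\pi}\int_0^{2\pi}F(e^{i\theta}Z)e^{-is\theta}d\theta \]
be the homogeneous part of degree $s$ of the extension $F$. Then $P(Z^0)=e^{sU(Z^0)}$. The weight is invariant under the circle action, so $\int_{\mathbb B}|P|^2e^{-2sU}\leq C$. This integrand is homogeneous of degree zero. Hence $\|P\|_{(s)}\leq C$, and $\|P\|_K\leq(2s)^C$ by \eqref{ltwo}.

Let $L(Z):=(L_a(Z))_{a\in X_s}\in\C^{N_s}$ be the vector of Lagrange polynomials of a Fekete set of degree $s$. Expanding $P$ by \eqref{lagrange} and evaluating at the arbitrary point $Z^0$ shows that
\[ |L(Z)|\geq(2s)^{-C}e^{sU(Z)}. \]
By \eqref{gradient}, the unit vector $\xi:=L/|L|$ is therefore a $(2s)^C$-Lipschitz function on the unit sphere.

It remains to reduce the number of polynomials to $d+1$. Let $\Gamma$ be a $(d+1)\times N_s$ matrix of independent standard complex Gaussian variables. With probability at least $3/4$, its Hilbert-Schmidt norm is at most $2\sqrt{(d+1)N_s}$. On that event, $|\Gamma\xi|$ is an $M$-Lipschitz function on $\PP^d$, where $M=(2s)^C$.

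Take an $\eta$-net of $\PP^d$ with at most $C\eta^{-2d}$ points. At each point, $\Gamma\xi$ is a standard Gaussian vector in $\C^{d+1}$. The probability that $|\Gamma\xi|\leq2M\eta$ somewhere on the net is consequently at most
\[ C\eta^{-2d}(2M\eta)^{2d+2}, \]
which is less than $1/2$ for $\eta=cM^{-d-1}$ with $c$ small. So some $\Gamma$ obeys the Hilbert-Schmidt bound and satisfies $|\Gamma\xi|\geq M\eta$ everywhere. Take $p:=\Gamma L$.
\end{proof}

\subsection{Exactness with bounds}
What remains is H\"ormander's division argument \cite{hormander}, with the dependence on $m$ recorded.

\begin{proof}[Proof of Lemma \ref{koszul}]
Take $p$ from Proposition \ref{generators}, and note that $2s\leq m$. Let $\mathcal F^{i,q}$ be the space of $L^2$ forms of type $(0,q)$ on $\PP^d$ with values in $(\bigwedge^i\C^{d+1})\otimes\mathcal O(m-is)$, normed by applying $\|\cdot\|_{(m-is)}$ to the coefficients. It is zero when $i>d+1$ or $q>d$. The formula for $\delta$ defines a map $\mathcal F^{i,q}\rightarrow\mathcal F^{i-1,q}$ of norm at most $m^C$. This map commutes with $\db$, which acts on each coefficient.

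Consider the smooth section
\[ \gamma:=|p|^{-2}\sum_{j=0}^d\overline{p_j}\,e_j \]
of $\C^{d+1}\otimes\mathcal O(-s)$. On the unit sphere, $|\gamma|=|p|^{-1}$ and $|\db\gamma|\leq C|\nabla p|\,|p|^{-2}$. By Proposition \ref{generators} and \eqref{gradient}, both $\gamma$ and $\db\gamma$ have pointwise norm at most $m^C$ in the chosen metric on $\mathcal O(-s)$. Moreover,
\begin{equation} \delta(\gamma\wedge g)+\gamma\wedge\delta g=g. \label{homotopy} \end{equation}

The following claim is proved by downward induction on $i$, for all $q\geq0$ at once: if $g\in\mathcal F^{i,q}$ satisfies $\delta g=0$ and $\db g=0$, then $g=\delta h$ for some $h\in\mathcal F^{i+1,q}$ with $\db h=0$ and $\|h\|\leq m^C\|g\|$.

For $i=d+1$, \eqref{homotopy} forces $g=0$. For $i\leq d$, put $h_1:=\gamma\wedge g$, so that $\delta h_1=g$. Since $\db g=0$, both $h_1$ and $\db h_1$ have norm at most $m^C\|g\|$. The form $\db h_1\in\mathcal F^{i+1,q+1}$ is $\db$-closed, and $\delta\db h_1=\db g=0$. By the induction hypothesis, $\db h_1=\delta h_2$ for a $\db$-closed $h_2\in\mathcal F^{i+2,q+1}$ with $\|h_2\|\leq m^C\|g\|$.

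Either $h_2=0$, or $i+2\leq d+1$ and hence $m-(i+2)s\geq0$. In both cases, using (B) in the second, $h_2=\db h_3$ for some $h_3\in\mathcal F^{i+2,q}$ with $\|h_3\|\leq C\|h_2\|$. Then $h:=h_1-\delta h_3$ satisfies
\[ \delta h=g,\qquad\db h=\db h_1-\delta h_2=0,\qquad\|h\|\leq m^C\|g\|. \]
The induction has $d+1$ steps, so the final exponent depends only on $(d,C_0,\alpha)$.

The $\db$-closed elements of $\mathcal F^{i,0}$ are exactly the elements of $E_i$. The case $q=0$ of the claim, combined with \eqref{ltwo}, proves the lemma. This completes the proofs of Theorems \ref{rate} and \ref{general}.
\end{proof}

\section{Further applications to Christoffel functions and optimal designs} \label{further}
Lemma \ref{trace} also transfers the rate to measures which are not supported on interpolation nodes. Let $\mu$ be a probability measure on $K$ such that $\|p\|_K\leq M\|p\|_{L^2(\mu)}$ for all $p\in\Pol_n$. Let $B_n:=\sum_j|P_j|^2$, where the $P_j$ form an orthonormal basis of $\Pol_n$ in $L^2(\mu)$. Thus $1/B_n$ is the Christoffel function of $\mu$.

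\begin{corollary} \label{christoffel}
If $K$ is as in Theorem \ref{general} and $n,k\geq1$, then every $f\in\Pol_k$ satisfies
\[ \left|\frac{1}{N_n}\int fB_n\,d\mu-\int f\,d\mu_K\right|\lesssim k\,\frac{\log^2(2n)+\log M}{n}\,\|f\|_K. \]
\end{corollary}
\begin{proof}
Assume that $f$ is real and $\|f\|_K\leq1$. Let $A'p$ be the orthogonal projection of $fp$ onto $\Pol_n$ in $L^2(\mu)$. Then $\|A'\|\leq1$, $\tr A'=\int fB_n\,d\mu$, and $A'$ agrees with $A_{X_n}$ on $\Pol_{n-k}$. By \eqref{discrete}, the identity map between the norms of $\ell^2(X_n)$ and $L^2(\mu)$ has condition number at most $MN_n^{3/2}$. Apply Lemma \ref{trace} and then Theorem \ref{general}.
\end{proof}

A $D$-optimal design of degree $n$ is a probability measure $\mu$ on $K$ which maximizes the Gram determinant of a basis of $\Pol_n$. By the theorem of Kiefer and Wolfowitz \cite{kw}, such a measure satisfies $B_n\leq N_n$ on $K$, with equality $\mu$-almost everywhere. Corollary \ref{christoffel} therefore applies with $M=N_n^{1/2}$ and estimates the moments of $\mu$ itself. Bloom, Bos, Levenberg, and Waldron \cite{bblw} proved that these designs converge to $\mu_K$. On a convex body, the argument given for Theorem \ref{rate} now shows that they satisfy \eqref{moments} and the upper bound in \eqref{wasserstein}.

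\begin{thebibliography}{99}
\bibitem{ab} V.~V. Andrievskii and H.-P. Blatt, \emph{Discrepancy of signed measures and polynomial approximation}, Springer, 2002.
\bibitem{baran} M. Baran, \emph{Bernstein type theorems for compact sets in $\R^n$}, J. Approx. Theory 69 (1992), 156--166.
\bibitem{bbwn} R. Berman, S. Boucksom, and D. Witt Nystr\"om, \emph{Fekete points and convergence towards equilibrium measures on complex manifolds}, Acta Math. 207 (2011), 1--27.
\bibitem{blatt} H.-P. Blatt, \emph{On the distribution of simple zeros of polynomials}, J. Approx. Theory 69 (1992), 250--268.
\bibitem{bbcl} T. Bloom, L. Bos, J.-P. Calvi, and N. Levenberg, \emph{Polynomial interpolation and approximation in $\C^d$}, Ann. Polon. Math. 106 (2012), 53--81.
\bibitem{bblw} T. Bloom, L. Bos, N. Levenberg, and S. Waldron, \emph{On the convergence of optimal measures}, Constr. Approx. 32 (2010), 159--179.
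\bibitem{blw1} L. Bos, N. Levenberg, and S. Waldron, \emph{On the spacing of Fekete points for a sphere, ball or simplex}, Indag. Math. 19 (2008), 163--176.
\bibitem{blw2} L. Bos, N. Levenberg, and S. Waldron, \emph{Pseudometrics, distances and multivariate polynomial inequalities}, J. Approx. Theory 153 (2008), 80--96.
\bibitem{dp} F. Dai and A. Prymak, \emph{Optimal polynomial meshes exist on any multivariate convex domain}, Found. Comput. Math. 24 (2024), 989--1018.
\bibitem{demailly82} J.-P. Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\db$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ec. Norm. Sup\'er. 15 (1982), 457--511.
\bibitem{demailly92} J.-P. Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. 1 (1992), 361--409.
\bibitem{dmn} T.-C. Dinh, X. Ma, and V.-A. Nguy\^en, \emph{Equidistribution speed for Fekete points associated with an ample line bundle}, Ann. Sci. \'Ec. Norm. Sup\'er. 50 (2017), 545--578.
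\bibitem{dubiner} M. Dubiner, \emph{The theory of multi-dimensional polynomial approximation}, J. Anal. Math. 67 (1995), 39--116.
\bibitem{gressman} P.~T. Gressman, \emph{Geometric averaging operators and nonconcentration inequalities}, arXiv preprint, 2019.
\bibitem{hormander} L. H\"ormander, \emph{Generators for some rings of analytic functions}, Bull. Amer. Math. Soc. 73 (1967), 943--949.
\bibitem{kw} J. Kiefer and J. Wolfowitz, \emph{The equivalence of two extremum problems}, Canad. J. Math. 12 (1960), 363--366.
\bibitem{klimek} M. Klimek, \emph{Pluripotential theory}, Oxford University Press, 1991.
\bibitem{lo} N. Lev and J. Ortega-Cerd\`a, \emph{Equidistribution estimates for Fekete points on complex manifolds}, J. Eur. Math. Soc. 18 (2016), 425--464.
\bibitem{mo} J. Marzo and J. Ortega-Cerd\`a, \emph{Equidistribution of Fekete points on the sphere}, Constr. Approx. 32 (2010), 513--521.
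\bibitem{ot} T. Ohsawa and K. Takegoshi, \emph{On the extension of $L^2$ holomorphic functions}, Math. Z. 195 (1987), 197--204.
\bibitem{pp} W. Paw{\l}ucki and W. Ple\'sniak, \emph{Markov's inequality and $C^\infty$ functions on sets with polynomial cusps}, Math. Ann. 275 (1986), 467--480.
\bibitem{sarantopoulos} Y. Sarantopoulos, \emph{Bounds on the derivatives of polynomials on Banach spaces}, Math. Proc. Cambridge Philos. Soc. 110 (1991), 307--312.
\bibitem{vu} D.-V. Vu, \emph{Equidistribution rate for Fekete points on some real manifolds}, Amer. J. Math. 140 (2018), 1311--1355.
\end{thebibliography}

\end{document}
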